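\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\AVR}{\operatorname{AVR}}
\numberwithin{equation}{section}

\begin{document}

\title[A dimension-free gap]{A dimension-free gap for the logarithmic
Sobolev constant of gradient solitons and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the sharp logarithmic Sobolev constant of a non-Gaussian
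gradient shrinking Ricci soliton differs from the Euclidean one by at least
$1/200$. This holds in every dimension and without curvature assumptions.
Round spheres show that the bound is optimal up to an absolute factor.
The proof rests on an explicit estimate of the full curvature tensor of a
Ricci flow by the pointed Nash entropy. We also obtain dimension-free gaps
for ancient solutions, for the $\nu$-entropy of closed manifolds, for the
asymptotic volume ratio of Ricci-flat manifolds, and for the volume of
positive Einstein manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$, $n\ge2$, be complete and connected, with scalar curvature $S$
and volume element $d\Gamma$. It is a gradient shrinking soliton, or
shrinker, when
\begin{equation}\label{soliton}
R_{ij}+f_{ij}=\tfrac12 g_{ij}
\end{equation}
for a smooth function $f$. The function $e^{-f}$ is then integrable, and we
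fix the additive constant in $f$ by $\int_M e^{-f}d\Gamma=(4\pi)^{n/2}$. The
quantity
$$
\mu_s\doteqdot S+|\nabla f|^2-f
$$
is constant on $M$, and $e^{-\mu_s}$ is the Gaussian density of the shrinker.
For a probability density $u=v^2$ and $\tau>0$, Perelman's entropy \cite{P} is
$$
\cW(g,u,\tau)=\int_M\Big\{\tau\big(4|\nabla v|^2+Sv^2\big)-v^2\log v^2\Big\}
d\Gamma-n-\frac n2\log(4\pi\tau).
$$
We write $\mu(g,\tau)$ for its infimum over $v\in C_c^\infty(M)$, and
$\nu(g)=\inf_{\tau>0}\mu(g,\tau)$.

Carrillo and Ni \cite[Theorem 1.1]{CN} proved the sharp logarithmic Sobolev
inequality (LSI) on shrinkers, namely $\mu(g,1)=-\mu_s$. They also proved that
$\mu_s\ge0$ when the curvature is bounded. Yokota \cite{Y1,Y2} removed the
curvature assumption and showed that $\mu_s\ge\varepsilon(n)>0$ unless $M$ is
the Gaussian soliton $\R^n$. Li and Wang \cite{LW} gave another proof of this
gap, and extended the LSI to all scales:
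\begin{equation}\label{allscales}
\nu(g)=-\mu_s .
\end{equation}
Local and singular versions of the gap are in \cite{CMZ,CZ,WZ}. The constants
in these results depend on $n$, and the underlying compactness arguments give
no value for them. In particular they leave open whether non-flat shrinkers
of large dimension can have Gaussian density arbitrarily close to one. Our
main result is that they cannot.

\begin{theorem}\label{main}
Let $(M^n,g,f)$ be a gradient shrinking soliton which is not isometric to
$\R^n$. Then
$$
\mu_s\ge\frac1{200}.
$$
Equivalently, a shrinker on which the LSI $\cW(g,u,1)\ge-\epsilon$ holds for
some $\epsilon<1/200$ is the Gaussian soliton.
\end{theorem}

The invariants $\mu_s(\Sph^n)$ decrease from $1-\log2$ to
$\frac12\log\frac e2=0.153\ldots$ (see \cite{CN,BuW}). Hence
Theorem~\ref{main} gives the true order of the gap as a function of $n$, and
$1/200$ is within a factor $31$ of the best absolute constant. One expects
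the optimal bound in dimension $n$ to be $\mu_s(\Sph^n)$. We do not prove
this; see Remark~\ref{sharp}.

The theorem is deduced in Section 4 from an estimate valid for general Ricci
flows. We denote by $\cN_{x,t}(\tau)\le0$ the pointed Nash entropy, whose
definition is recalled in Section 3. Throughout the paper tensors carry the
Hilbert--Schmidt norm, so that $|\Rm|^2=\sum R_{ijkl}^2$.

\begin{theorem}\label{pointwise}
Let $(M^n,g(t))$, $t\in[t_0-\tau,t_0]$, be a complete Ricci flow with
$|\Rm|\le1/\tau$. Then for every $x_0\in M$,
$$
\tau^2|\Rm|^2(x_0,t_0)\le-200\,\cN_{x_0,t_0}(\tau).
$$
\end{theorem}

This estimate may be compared with the $\varepsilon$-regularity theorems of
Hein--Naber \cite{HN} and Bamler \cite{B}. Those theorems are local, while
ours has absolute and explicit constants. It has the following consequences.

\begin{corollary}\label{flows}
Let $0\le\epsilon<1/200$ and $\theta=\sqrt{200\epsilon}$.
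\begin{enumerate}
\item[i)] A complete Ricci flow on $[0,T]$ with bounded curvature, such that
$\cN_{x,t}(\tau)\ge-\epsilon$ for all $x$ and all $0<\tau<t\le T$, satisfies
$t\,|\Rm|\le\theta/(1-\theta)$.
\item[ii)] A complete ancient Ricci flow with bounded curvature on compact
time intervals, such that $\cN_{x,t}(\tau)\ge-\epsilon$ for all $x,t,\tau$,
is flat.
\item[iii)] Every closed Riemannian manifold satisfies $\nu(g)\le-1/200$.
\end{enumerate}
\end{corollary}

Gap theorems for ancient solutions with constants depending on $n$ are due to
Yokota \cite{Y1} and Y.~Zhang \cite{Z}. Their model is Anderson's gap lemma
\cite{A} for the asymptotic volume ratio $\AVR$ of a Ricci-flat manifold.
Honda and Mondino \cite{HM} determined its sharp constant in dimension four,
and also discuss the analogous gap, with a constant depending on $n$, for
positive Einstein manifolds. In Section 5 we remove the dimension from both.

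\begin{theorem}\label{einstein}\
\begin{enumerate}
\item[i)] A complete Ricci-flat manifold which is not isometric to $\R^n$
satisfies $\AVR\le e^{-1/200}$.
\item[ii)] There is an absolute constant $\epsilon_0>0$ with the following
property. If $(\Sigma^n,g)$, $n\ge2$, is closed and connected,
$\Ric=(n-1)g$, and $\Sigma$ is not isometric to the unit sphere, then
$\Vol(\Sigma)\le(1-\epsilon_0)\Vol(\Sph^n)$.
\end{enumerate}
\end{theorem}

Our argument starts from an identity of Bamler \cite[Section 5]{B}, which
relates the Nash entropy to the Fisher information of the heat kernel with
respect to its base point. The corresponding Fisher metric was studied
recently by Chow and Koirala \cite{CK}, who use it to construct splitting
maps, and in the static case by Ge \cite{G}. We bound the defect of the
Fisher information from below by the curvature. To do so we follow an
$\R^n$-valued heat solution $U$ along the semigroup, in the manner of Bakry and
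\'Emery \cite{BE}, and go one derivative further than usual. Since
$\nabla^3U$ contains $\Rm(\cdot,\cdot)\nabla U$, the map $dU$ cannot stay close
to an isometry where the curvature is large. Recovering curvature from
derivatives of splitting maps is an idea familiar from the work of Jiang and
Naber \cite{JN}. The new point is that all $n$ components of $U$ can be
treated together, with no loss depending on $n$. The algebra needed for this
is in Section 2.

\section{Dimension-free estimates on the curvature tensor}

Our sign convention makes $R_{ijij}$ a sectional curvature. We write
$\Box=\partial_t-\Delta$ and use Uhlenbeck's evolving orthonormal frames. Along
a Ricci flow, $\Box\Rm=Q(\Rm)$, where
$$
Q(R)_{ijkl}=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}
$$
is again an algebraic curvature tensor (see \cite[Chapter 2]{Br}). If
$\Box u=0$, then $\Box\,du=0$ in these frames, and $\nabla^2u$ solves the
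Lichnerowicz heat equation. Thus
\begin{equation}\label{bochner}
\Box|\nabla u|^2=-2|\nabla^2u|^2,\qquad
\Box|\nabla^2u|^2=-2|\nabla^3u|^2+4R_{ijkl}u_{ik}u_{jl}.
\end{equation}

An algebraic curvature tensor $R$ defines two self-adjoint operators,
$$
(\hat R\omega)_{ij}=R_{ijkl}\omega_{kl},\qquad (Aa)_{ik}=R_{ijkl}a_{jl},
$$
the first on skew matrices and the second on all matrices. Both have
Hilbert--Schmidt norm $|R|$. The operator $A$ commutes with transposition. By
the Bianchi identity it equals $\frac12\hat R$ on skew matrices. Its
restriction $\mathring R$ to symmetric matrices therefore has
$|\mathring R|^2=\frac34|R|^2$, and
\begin{equation}\label{cubic}
\langle Q(R),R\rangle=\tr\hat R^3+4\tr A^3
=\tfrac32\tr\hat R^3+4\tr\mathring R^3 .
\end{equation}

\begin{lemma}\label{second}
Let $|R|=1$, and let $x\ge y\ge0$ be the positive parts of the two largest
eigenvalues of $\mathring R$. Then $x^2+y^2\le\frac12$ and
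$\tr\mathring R^3\le\frac38$.
\end{lemma}

\noindent{\sl Proof.} Let $a,b$ be corresponding orthonormal eigenvectors. Put
$T_{ijkl}=x\,a_{ik}a_{jl}+y\,b_{ik}b_{jl}$ and $T'_{ijkl}=T_{jikl}$. Since
$|\tr(abab)|\le\tr(a^2b^2)\le(\tr a^4\,\tr b^4)^{1/2}$, we have
$$
\langle T,T'\rangle=x^2\tr a^4+y^2\tr b^4+2xy\tr(abab)\ge0 .
$$
Hence $|T-T'|^2\le2|T|^2$, and
$$
x^2+y^2=|T|^2=\langle R,T\rangle=\tfrac12\langle R,T-T'\rangle\le|T|/\sqrt2 .
$$
This is the first claim.

Next, $\tr\mathring R^3\le x^3+y(\frac34-x^2)$. If $x\le\frac12$, this is at
most $\frac34x\le\frac38$. Otherwise write $x^2=(2-z^2)/4$ with $0\le z\le1$.
Then $y\le z/2$, and it suffices to show that $(2-z^2)^{3/2}\le3-z-z^3$. We have
$$
(3-z-z^3)^2-(2-z^2)^3=(1-z)\big[1-5z+8z^2+2z^3(1-z-z^2)\big].
$$
For $z\le\frac12$ the bracket is positive, because $1-5z+8z^2>0$ and
$1-z-z^2>0$. For $z\ge\frac12$ it is at least
$1-5z+6z^2=(1-2z)(1-3z)\ge0$. \qed

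\begin{lemma}\label{reaction}
In every dimension, $\langle Q(R),R\rangle\le c_0|R|^3$, where
$c_0=\frac14(3+\sqrt{33})<2.19$.
\end{lemma}

\noindent{\sl Proof.} Let $R$ maximize $\langle Q(R),R\rangle$ on the unit
sphere, with maximum value $c>0$. By \eqref{cubic} the gradient of this cubic
form is $3Q(R)$, so $Q(R)=cR$. Write
$R=\sum_\alpha\lambda_\alpha\,\omega^\alpha\otimes\omega^\alpha$, where the
$\omega^\alpha$ form an orthonormal basis of skew matrices and $\lambda_1$ is the
largest eigenvalue. Contracting $Q(R)=cR$ with $\omega^1\otimes\omega^1$ gives
$$
c\lambda_1=\lambda_1^2+\sum_{\beta,\gamma}\lambda_\beta\lambda_\gamma
\langle[\omega^1,\omega^\beta],\omega^\gamma\rangle^2
\le\lambda_1^2+\sum_{\beta\ne1}\lambda_\beta^2\,\big|[\omega^1,\omega^\beta]\big|^2 .
$$
We recall why the commutators have norm at most one. The eigenvalues
$i\vartheta_j$ of $\omega^1$ satisfy $\sum\vartheta_j^2=1$, and the nonzero ones
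come in opposite pairs. The skew-adjoint operator $[\omega^1,\cdot\,]$ on skew
matrices has eigenvalues $i(\vartheta_j+\vartheta_k)$, $j<k$. If $\vartheta_j$
and $\vartheta_k$ have the same sign, then
$\vartheta_j^2+\vartheta_k^2\le\frac12$. In all cases
$|\vartheta_j+\vartheta_k|\le1$.

It follows that $c\lambda_1\le1$, and hence $\tr\hat R^3\le1/c$. Now
\eqref{cubic} and Lemma~\ref{second} give $c\le\frac3{2c}+\frac32$, that is,
$c\le c_0$. \qed

\medskip
We shall measure curvature by means of the function
$$
\phi(x)=\frac{3x^2}{3+x^2}.
$$

\begin{corollary}\label{evolution}
Along a Ricci flow, every solution of $\Box u=0$ satisfies
\begin{equation}\label{hess}
\Box|\nabla^2u|^2\le-2|\nabla^3u|^2+2\sqrt2\,|\Rm|\,|\nabla^2u|^2 .
\end{equation}
Moreover,
\begin{align}
\Box|\Rm|^2&\le-2|\nabla\Rm|^2+2c_0|\Rm|^3,\label{rm}\\
\Box\,\phi(|\Rm|)&\le\tfrac32c_0\,\phi(|\Rm|)
\qquad\text{wherever }|\Rm|\le1.\label{phi}
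\end{align}
\end{corollary}

\noindent{\sl Proof.} The first two inequalities follow from \eqref{bochner}
and the two lemmas. By Kato's inequality, $\Box|\Rm|\le c_0|\Rm|^2$ where
$\Rm\ne0$. On $[0,1]$ we have
$$
\phi'\ge0,\qquad \phi''=\frac{54(1-x^2)}{(3+x^2)^3}\ge0,\qquad
x^2\phi'=\frac{6x}{3+x^2}\,\phi\le\frac32\phi .
$$
This gives \eqref{phi} where $\Rm\neq0$. At a zero of $\Rm$ the smooth function
$\phi(|\Rm|)$ has zero time derivative and nonnegative Laplacian, so
\eqref{phi} holds there too. \qed

\medskip
For a smooth map $U=(u^1,\dots,u^n):M^n\to\R^n$ we set
$$
D=\min_O|dU-O|^2=|dU|^2-2\|dU\|_1+n .
$$
The minimum is over linear isometries $O$ from the tangent space to $\R^n$,
and $\|\cdot\|_1$ is the sum of the singular values.

\begin{lemma}\label{third}
Every smooth map $U:M^n\to\R^n$ satisfies
$\;3|\nabla^3U|^2\ge\phi(|\Rm|)-\frac32D$.
\end{lemma}

\noindent{\sl Proof.} Define $L:v\mapsto R_{ijkl}v_l$, so that $|L|=|\Rm|$. In a
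nonzero component $R_{ijkl}$ at most two indices equal $1$. Hence
$4\sum_{ijk}R_{ijk1}^2\le2|\Rm|^2$ in every orthonormal frame, and the operator
norm of $L$ is at most $|\Rm|/\sqrt2$.

Let $T_{ijk}=\nabla_i\nabla_j\nabla_ku$, which is symmetric in $j,k$. Then
$$
0\le|T_{ijk}+T_{jki}+T_{kij}|^2=3|T|^2+6T_{ijk}T_{jik}.
$$
By the Ricci identity,
$$
|L\nabla u|^2=|T_{ijk}-T_{jik}|^2=2|T|^2-2T_{ijk}T_{jik}\le3|T|^2 .
$$
Summing over the components of $U$ gives $|L\circ dU^*|^2\le3|\nabla^3U|^2$.
If $O$ realizes $D$, then
$$
|\Rm|=|L\circ O^*|\le\sqrt3\,|\nabla^3U|+|\Rm|\sqrt{D/2}.
$$
The Cauchy--Schwarz inequality now yields
$|\Rm|^2\le(1+\frac13|\Rm|^2)(3|\nabla^3U|^2+\frac32D)$, which is the
claim. \qed

\section{Fisher information and the Nash entropy}

In this section $(M^n,g(t))$ is a complete Ricci flow with bounded curvature.
Let $K(x,t;y,s)$ be its heat kernel, and set
$$
P_{s,t}v(x)=\int_MK(x,t;y,s)\,v(y)\,d\Gamma_s(y),\qquad s<t .
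$$
If $v$ depends on time, it is understood to be evaluated at time $s$. We have
$P_{s,t}1=1$ and $P_{r,t}P_{s,r}=P_{s,t}$. If $v$ is smooth and bounded, and
$\Box v$ is bounded or has a sign, then
\begin{equation}\label{duhamel}
v(\cdot,t)=P_{s,t}v+\int_s^tP_{r,t}(\Box v)\,dr .
\end{equation}

The pointed Nash entropy is
$$
\cN_{x,t}(\tau)=-\int_M(K\log K)(x,t;y,t-\tau)\,d\Gamma_{t-\tau}(y)
-\frac n2\log(4\pi e\tau).
$$
It is the average over $\sigma\in(0,\tau)$ of
$\cW\big(g(t-\sigma),K(x,t;\cdot,t-\sigma),\sigma\big)$, which is nonpositive
and nonincreasing in $\sigma$. See \cite{HN} and \cite[Proposition 5.2]{B},
and \cite{CTY} for the noncompact case. Consequently $\cN_{x,t}$ is
nonpositive and nonincreasing, and
\begin{equation}\label{nu-nash}
\nu(g(s))\ge-\epsilon\ \text{ for all } s\in[t-\tau,t]
\quad\Longrightarrow\quad\cN_{x,t}(\tau)\ge-\epsilon .
\end{equation}

From now on the time interval is $[0,1]$, and all derivatives of the curvature
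are assumed bounded. We define the Fisher information in the base point, and
its defect, by
$$
I(x,t)=\int_M\frac{|\nabla_xK|^2}{K}(x,t;y,0)\,d\Gamma_0(y),\qquad
\delta(x,t)=n-2t\,I(x,t).
$$
We first express $\delta$ through heat solutions. Fix $(x,t)$ with $t>0$, and
identify $T_xM$ isometrically with $\R^n$. Given
$U_0\in C_c^\infty(M;\R^n)$, let $U(\cdot,s)=P_{0,s}U_0$. This solution is bounded
together with all its derivatives. Let $B=dU(x,t)$, viewed as an $n\times n$
matrix, and put
$$
m(s)=P_{s,t}\big(|dU|^2\big)(x)-2\tr B+n,\qquad0\le s\le t .
$$

\begin{lemma}\label{defect}
With this notation,
\begin{align}
m(s)&=m(t)+2\int_s^tP_{r,t}\big(|\nabla^2U|^2\big)(x)\,dr,\label{m1}\\
m(s)&\ge P_{s,t}D\,(x)\ge0,\label{m2}\\
t\,\delta(x,t)&\ge\inf_{U_0}\int_0^tm(s)\,ds .\label{m3}
\end{align}
In particular $\delta\ge0$.
\end{lemma}

\noindent{\sl Proof.} Identity \eqref{m1} follows from \eqref{bochner} and
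\eqref{duhamel}.

For $\eta>0$, consider the function $F_\eta(Z)=\tr(Z^*Z+\eta^2)^{1/2}$ of a square
matrix $Z$. It is smooth and invariant under changes of orthonormal frame. It
is also convex, being the sum of the singular values of the matrix obtained
by stacking $Z$ on $\eta\,\mathrm{Id}$. Since $\Box\,dU=0$, we get
$\Box F_\eta(dU)\le0$. Applying \eqref{duhamel} and letting $\eta\to0$ gives
$$
P_{s,t}\|dU\|_1(x)\ge\|B\|_1\ge\tr B,
$$
which is \eqref{m2}.

Finally, let $\xi(y)=\nabla_x\log K(x,t;y,0)\in\R^n$, so that
$\tr B=P_{0,t}\langle\xi,U_0\rangle(x)$. From $\Box|U|^2=-2|dU|^2$ we obtain
$$
2\int_0^tm\,ds=P_{0,t}|U_0|^2(x)-|U(x,t)|^2-4t\tr B+2nt
\le2nt-P_{0,t}\big(4t\langle\xi,U_0\rangle-|U_0|^2\big)(x).
$$
The supremum over $U_0$ of $P_{0,t}(4t\langle\xi,U_0\rangle-|U_0|^2)(x)$ is
$4t^2I(x,t)$, as one sees by approximating $2t\xi$ with compactly supported
maps. This proves \eqref{m3}. \qed

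\medskip
The next lemma is the integrated form of Bamler's identity. We include the
short proof.

\begin{lemma}\label{nash}
For every $x_0\in M$,
$$
-\cN_{x_0,1}(1)\ge\int_0^1\frac1{2t}\,P_{t,1}\delta\,(x_0)\,dt .
$$
\end{lemma}

\noindent{\sl Proof.} Fix $\sigma\in(0,1)$ and $y\in M$. The function
$k=K(\cdot,\cdot\,;y,0)$ is bounded on $M\times[\sigma,1]$, and
$\Box(-k\log k)=|\nabla k|^2/k\ge0$. Apply \eqref{duhamel} to $-k\log k$ and
integrate in $y$. The Gaussian upper bound for $K$ \cite{CTY} and volume
comparison show that $\int|K\log K|(z,\sigma;y,0)\,d\Gamma_0(y)$ grows at most
linearly in $d(x_0,z)$, so Fubini's theorem applies. Since
$I-\frac n{2t}=-\frac\delta{2t}$, the result is
$$
\cN_{x_0,1}(1)=P_{\sigma,1}\big(\cN_{\cdot,\sigma}(\sigma)\big)(x_0)
-\int_\sigma^1\frac1{2t}\,P_{t,1}\delta\,(x_0)\,dt .
$$
The first term on the right is nonpositive. Now let $\sigma\to0$. \qed

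\medskip
We come to the key estimate. Its weight is the function
$$
a(s)=\int_0^s2r\,e^{-\sqrt2\,r}\,dr=1-(1+\sqrt2\,s)e^{-\sqrt2\,s},
$$
which satisfies $a(0)=a'(0)=0$, $a\ge0$, $a'\ge0$ and
$a''+2\sqrt2\,a'+2a=2$.

\begin{proposition}\label{key}
If $|\Rm|\le1$ on $M\times[0,1]$, then
$$
t\,\delta(x,t)\ge\frac23\int_0^ta(s)\,P_{s,t}\phi(|\Rm|)(x)\,ds .
$$
\end{proposition}

\noindent{\sl Proof.} Take any $U_0$, and write
$E_j(s)=P_{s,t}(|\nabla^jU|^2)(x)$ and $\Phi(s)=P_{s,t}\phi(|\Rm|)(x)$. We have
three relations:
$$
m'=-2E_2,\qquad E_2'\le-2E_3+2\sqrt2\,E_2,\qquad 3E_3\ge\Phi-\tfrac32m .
$$
The first is \eqref{m1}. The second follows from \eqref{hess} and
\eqref{duhamel}. The third follows from Lemma~\ref{third} and \eqref{m2}.
Together they give
$$
m''-2\sqrt2\,m'+2m\ge\tfrac43\Phi .
$$
Multiply by $a$ and integrate by parts:
$$
\frac43\int_0^ta\Phi\,ds\le
\big(am'-a'm-2\sqrt2\,am\big)(t)+2\int_0^tm\,ds .
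$$
The boundary term is nonpositive, because $m'\le0\le m$. Taking the infimum
over $U_0$ and using \eqref{m3} completes the proof. \qed

\section{Main result and applications}

\noindent{\sl Proof of Theorem \ref{pointwise}.} It suffices to prove the estimate
with $\tau$ replaced by any $\tau'<\tau$, since $\cN_{x_0,t_0}$ is nonincreasing.
By Shi's estimates and scaling, we may therefore assume that the flow is as in
Section 3, with $t_0=\tau=1$ and $|\Rm|\le1$. Combining Lemma~\ref{nash},
Proposition~\ref{key} and the semigroup property, we find
\begin{align*}
-\cN_{x_0,1}(1)&\ge\int_0^1\frac1{3t^2}\int_0^ta(s)\,
P_{s,1}\phi(|\Rm|)(x_0)\,ds\,dt\\
&=\frac13\int_0^1\frac{1-s}{s}\,a(s)\,P_{s,1}\phi(|\Rm|)(x_0)\,ds .
\end{align*}
Put $\gamma=\frac32c_0<3.285$ and $\beta=\frac23\sqrt2<0.943$. By \eqref{phi},
and since $\phi(x)\ge\frac34x^2$ on $[0,1]$,
$$
P_{s,1}\phi(|\Rm|)(x_0)\ge\tfrac34\,e^{-\gamma(1-s)}\,|\Rm|^2(x_0,1).
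$$
Jensen's inequality gives
$a(s)=s^2\int_0^12r\,e^{-\sqrt2\,sr}dr\ge s^2e^{-\beta s}$. Using it once more,
for the probability measure $6s(1-s)\,ds$, we obtain
$$
-\cN_{x_0,1}(1)\ge\frac{|\Rm|^2(x_0,1)}4\int_0^1s(1-s)\,
e^{-\beta s-\gamma(1-s)}\,ds
\ge\frac{e^{-(\beta+\gamma)/2}}{24}\,|\Rm|^2(x_0,1).
$$
Finally $(\beta+\gamma)/2<2.12$ and $e^{2.12}=8.331\ldots<200/24$. \qed

\medskip
To treat shrinkers of possibly unbounded curvature we use a blow-up, as in
\cite{A,Y1}. It is carried out in a fixed dimension, but it costs nothing in
the constant.

\begin{proposition}\label{blowup}
Let $(M^n,g(t))$, $t\le0$, be a Ricci flow such that $g(0)$ is complete and not
flat, and $\nu(g(t))\ge-\epsilon$ for all $t$. Suppose that there is a proper
function $\rho:M\to[0,\infty)$, $1$-Lipschitz for $g(0)$, such that for all $r$
$$
|\Rm|\le q(r)\doteqdot\max_{\{\rho\le r\}}|\Rm|(\cdot,0)
\qquad\text{on }\{\rho\le r\}\times(-\infty,0].
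$$
Then $\epsilon\ge1/200$.
\end{proposition}

\noindent{\sl Proof.} We claim that for every integer $k\ge1$ there is an $r$ with
$q(r)>0$ and
$$
q\big(r+k\,q(r)^{-1/2}\big)\le(1+1/k)\,q(r).
$$
If not, start from some $r_0$ with $q(r_0)>0$ and set
$r_{j+1}=r_j+k\,q(r_j)^{-1/2}$. Then $q(r_j)\ge(1+1/k)^jq(r_0)$. So the $r_j$ are
bounded while $q(r_j)\to\infty$, which contradicts the properness of $\rho$.

For such an $r$ put $q_k=q(r)$, and choose $x_k\in\{\rho\le r\}$ with
$|\Rm|(x_k,0)=q_k$. The flows $g_k(t)=q_k\,g(t/q_k)$ satisfy $|\Rm|(x_k,0)=1$ and
$$
|\Rm|\le1+1/k\qquad\text{on }B_{g_k(0)}(x_k,k)\times(-\infty,0].
$$
They also satisfy $\nu(g_k(t))\ge-\epsilon$. By Perelman's argument
\cite[Section 4]{P}, the volumes of $B_{g_k(0)}(x_k,1)$ are bounded below
independently of $k$. By the local form of Hamilton's compactness theorem
\cite[Chapter 5]{MT}, a subsequence converges smoothly to a complete ancient
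flow $(M_\infty,g_\infty(t),x_\infty)$ with $|\Rm|\le1$ and
$|\Rm|(x_\infty,0)=1$. Since $\nu$ is defined by compactly supported test
functions, $\nu(g_\infty(t))\ge-\epsilon$ for all $t$. Now \eqref{nu-nash} and
Theorem~\ref{pointwise} give
$-\epsilon\le\cN_{x_\infty,0}(1)\le-1/200$. \qed

\medskip
\noindent{\sl Proof of Theorem \ref{main}.} A flat shrinker has
$\nabla^2f=\frac12g$ and is isometric to $\R^n$. So we may assume that $g$ is not
flat. The associated Ricci flow is $g(t)=(1-t)\varphi_t^*g$, where
$\varphi_0=\mathrm{id}$ and $\partial_t\varphi_t=(1-t)^{-1}\nabla f\circ\varphi_t$.
By \eqref{allscales}, which is the first theorem of \cite{LW}, we have
$\nu(g(t))=-\mu_s$ for all $t$.

Since $S\ge0$ by \cite{Ch}, we have $|\nabla f|^2\le f+\mu_s$. Hence
$\rho=2\sqrt{f+\mu_s}$ is $1$-Lipschitz. It is proper because $f$ grows
quadratically \cite[Lemma 2.1]{CN}. For $t\le0$ we have
$f\circ\varphi_t\le f$ and
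$$
|\Rm_{g(t)}|(x)=(1-t)^{-1}|\Rm_g|(\varphi_t(x)).
$$
Thus Proposition~\ref{blowup} applies with $\epsilon=\mu_s$. \qed

\medskip
\noindent{\sl Proof of Corollary \ref{flows}.} i) Let
$\Lambda=\sup t|\Rm|$, which is finite and may be assumed positive. Given
$(x_0,t_0)$ with $t_0>0$, put $\tau=t_0/(1+\Lambda)$. On $M\times[t_0-\tau,t_0]$ we
have $|\Rm|\le\Lambda/(t_0-\tau)=1/\tau$. Theorem~\ref{pointwise} gives
$t_0|\Rm|(x_0,t_0)\le\theta(1+\Lambda)$. Hence $\Lambda\le\theta(1+\Lambda)$.

ii) Apply i) on intervals whose initial time tends to $-\infty$.

iii) Suppose that $\nu(g)\ge-\epsilon$ with $\epsilon<1/200$, and let $\lambda$ be
the lowest eigenvalue of $-4\Delta+S$. Testing with its eigenfunction gives
$\mu(g,\tau)\le\tau\lambda-\frac n2\log\tau+C(g)$, so $\lambda>0$. Along the Ricci
flow starting from $g$ we have $\lambda'\ge\frac2n\lambda^2$, and $\nu$ is
nondecreasing \cite{P}. The first fact forces a singularity in finite time.
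The second, together with \eqref{nu-nash} and i), keeps the curvature bounded
up to that time. This is a contradiction. \qed

\begin{remark}\label{sharp}
Let $\varepsilon_n$ be the infimum of $\mu_s$ over non-flat $n$-dimensional
shrinkers. Products with a line show that $\varepsilon_n$ is nonincreasing, and
we have proved that
$$
\tfrac1{200}\le\lim_{n\to\infty}\varepsilon_n\le\tfrac12\log\tfrac e2 .
$$
The natural guess $\varepsilon_n=\mu_s(\Sph^n)$ is closely related to
B.~Wang's conjecture that the round sphere maximizes $\nu$ among closed
manifolds. See \cite{BuW}, where the latter is proved for $n\le3$. We have
proved neither statement for $n\ge4$. Our argument counts only the entropy
lost at the curvature scale of a single point, and it is not sharp on the
sphere.
\end{remark}

\section{Ricci-flat and Einstein manifolds}

\noindent{\sl Proof of Theorem \ref{einstein} i).} We may assume that $\AVR>0$.
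Then $g$ is not flat, since a complete flat manifold with Euclidean volume
growth is $\R^n$. The sharp LSI for nonnegative Ricci curvature \cite{BKT}
states that, for $v\in C_c^\infty(M)$ with $\int v^2d\Gamma=1$,
$$
\int_Mv^2\log v^2\,d\Gamma\le\frac n2\log\Big(\frac2{\pi en}
\int_M|\nabla v|^2d\Gamma\Big)-\log\AVR .
$$
Applying $\log z\le z-1$ to $z=\frac{8\tau}n\int|\nabla v|^2d\Gamma$, we get
$\nu(g)\ge\log\AVR$. Now use Proposition~\ref{blowup} for the static flow,
with $\rho$ the distance from a point. \qed

\medskip
For the second part we pass to the cone over $\Sigma$. Its curvature is unbounded
near the vertex, so the argument of Proposition~\ref{key} has to be localized.

\medskip
\noindent{\sl Proof of Theorem \ref{einstein} ii).} Below, $C$ denotes positive
absolute constants. Put $\Theta=\Vol(\Sigma)/\Vol(\Sph^n)$. If $\Sigma$ has
constant curvature, it is a nontrivial quotient of $\Sph^n$ and
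$\Theta\le\frac12$. Otherwise $n\ge4$ and the Weyl tensor $W$ is not identically
zero. Let $w=\max|W|=|W|(z_0)$.

The cone $X=(0,\infty)\times\Sigma$, with metric $dr^2+r^2g$, is Ricci-flat of
dimension $n+1$, and $|\Rm_X|=r^{-2}|W|$. We regard it as a static Ricci flow.
By \eqref{rm}, $\Delta|\Rm|\ge-c_0|\Rm|^2$ at the point $(1,z_0)$. Since
$\Delta r^{-2}=(6-2n)r^{-4}$ and $z_0$ is a maximum point of $|W|$, this gives
\begin{equation}\label{weyl}
w\ge\frac{2n-6}{c_0}\ge\frac n5 .
\end{equation}
Let $x_0=(\sqrt w,z_0)$, so that $|\Rm|(x_0)=1$. Fix once and for all a smooth
function $\zeta:\R\to[0,1]$, supported in $[\frac12,2]$, with $\zeta(1)=1$. Set
$\chi=\zeta(r/\sqrt w)$. We have
$\Delta\chi=\zeta''/w+n\zeta'/(r\sqrt w)$, so \eqref{weyl} yields
\begin{equation}\label{cutoff}
|\nabla\chi|+|\Delta\chi|\le C,\qquad
|\Rm|\le4\ \text{ on the support of }\chi .
\end{equation}

We need some known facts about the heat flow on $X$. The completion of $X$ is
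an $\mathrm{RCD}(0,n+1)$ space \cite{K}, and its vertex $o$ has zero capacity.
Hence $X$ is stochastically complete, \eqref{duhamel} holds, and the heat flow
does not increase the Lipschitz constant of a function. The heat kernel is
continuous up to the vertex, and it satisfies two-sided Gaussian bounds
\cite{JLZ} and the Li--Yau inequality \cite{J}.

The Li--Yau inequality shows that the Nash entropy $\cN_x(\tau)$ is
nonincreasing in $\tau$. For $x\in X$ it tends to $0$ as $\tau\to0$. By scaling
it tends to $\cN_o(1)$ as $\tau\to\infty$. The heat kernel from the vertex at
time one is $\Theta^{-1}(4\pi)^{-(n+1)/2}e^{-r^2/4}$, so
$\cN_o(1)=\log\Theta$. Thus
\begin{equation}\label{cone}
\log\Theta\le\cN_x(\tau)\le0 .
\end{equation}
The proofs of Lemmas~\ref{defect} and \ref{nash} use only \eqref{duhamel}, the
boundedness of $U$ and $dU$, the Gaussian bound and $\cN\le0$. Both lemmas
therefore hold on $X$, with $n+1$ in place of $n$.

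Fix $(x,t)$ with $0<t\le1$, and let $U$, $m$ and $E_2$ be as in Section 3. From
\eqref{hess}, \eqref{cutoff} and the Cauchy--Schwarz inequality,
$$
\Box\big(\chi^2|\nabla^2U|^2\big)\le-\chi^2|\nabla^3U|^2+C|\nabla^2U|^2 .
$$
Hence $G(s)=P_{s,t}(\chi^2|\nabla^2U|^2)(x)$ satisfies $0\le G\le E_2$ and
$$
P_{s,t}\big(\chi^2|\nabla^3U|^2\big)(x)\le-G'(s)+CE_2(s).
$$
Multiply by $s^2$, integrate by parts, and use \eqref{m1}:
$$
\int_0^ts^2P_{s,t}\big(\chi^2|\nabla^3U|^2\big)(x)\,ds
\le C\int_0^tsE_2\,ds\le C\int_0^tm\,ds .
$$
Put $\psi=\chi^2|\Rm|^2$. Lemma~\ref{third} and \eqref{cutoff} give
$\psi\le C(\chi^2|\nabla^3U|^2+D)$. By \eqref{m2} and \eqref{m3} we conclude that
$$
\int_0^ts^2P_{s,t}\psi(x)\,ds\le C\,t\,\delta(x,t).
$$
Inserting this in Lemma~\ref{nash} and using \eqref{cone}, we obtain
$$
-\log\Theta\ge-\cN_{x_0}(1)\ge\frac1C\int_0^1s(1-s)\,P_{s,1}\psi(x_0)\,ds .
$$
Finally, \eqref{rm} and \eqref{cutoff} imply
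$$
\Delta\psi\ge2\chi^2|\nabla\Rm|^2-C\chi|\nabla\Rm|-C\ge-C .
$$
Since $\psi\ge0$ and $\psi(x_0)=1$, it follows that
$P_{s,1}\psi(x_0)\ge\max\{0,\,1-C(1-s)\}$. So $-\log\Theta$ is bounded below by a
positive absolute constant. \qed

\begin{remark}
For a positive Einstein manifold, regarded as a shrinker,
$\mu_s=\mu_s(\Sph^n)-\log\Theta$. Within this class the sharp bound of Remark
\ref{sharp} is Bishop's theorem. Theorem \ref{einstein} adds a second gap which
is uniform in $n$: every such shrinker other than the round sphere has
$\mu_s\ge\mu_s(\Sph^n)+\epsilon_0$.
\end{remark}

\end{document}
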